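\documentclass[12pt]{article}
\usepackage[top=2cm, bottom=2cm, left=3cm, right=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim*}{Claim}
\newenvironment{cproof}{\begin{proof}[Proof of the claim]}{\end{proof}}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\FSym}{\mathrm{FSym}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ul}{\underline}
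\newcommand{\defin}[1]{\textbf{\textit{#1}}}

\title{Unitary representations of the infinite multisymmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G_n$ be the Polish group of $n$-tuples of permutations of a countable set that agree outside a finite set. We classify the irreducible unitary representations of $G_n$ for every $n$ and deduce that $G_n$ is of type I. The case $n=2$ contains the theorems of Thoma, Olshanski and Okounkov on the infinite symmetric group. The proof combines dissociation with a decomposition theorem for symmetric tensor categories without duals. We also obtain a noncommutative de Finetti theorem for the rational Urysohn space $\Q\U$: we determine the $\Isom(\Q\U)$-invariant positive definite functions on every finite power of the finitary symmetric group of $\Q\U$.
\end{abstract}

\tableofcontents

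\section{Introduction}

Let $\Omega$ be a countably infinite set and $n\geq 1$. The \defin{multisymmetric group} $G_n$ consists of the tuples $(g_1,\dots,g_n)\in\Sym(\Omega)^n$ whose entries agree outside a finite set. The diagonal $K\simeq\Sym(\Omega)$, with the topology of pointwise convergence, is declared to be an open subgroup. This makes $G_n$ a non-archimedean Polish group. For $n\geq2$ it is locally Roelcke precompact but not Roelcke precompact, like the isometry group of the integral Urysohn space.

Tsankov \cite{Tsankov} classified the unitary representations of Roelcke precompact non-archimedean Polish groups, extending Lieberman's theorem \cite{Lieberman} for $G_1=\Sym(\Omega)$. Barritault, Jahel and Joseph \cite{BJJ,BJJ2} went beyond Roelcke precompactness by means of a conditional orthogonality property called dissociation, which they established for the isometry groups of the Urysohn spaces $\U_\Delta$. For all these groups, each irreducible representation is induced from a finite quotient of an open subgroup.

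The picture changes when only an open subgroup is dissociated, and the groups $G_n$ are the basic examples. The spherical functions of $(G_2,K)$ are the extreme characters of the finitary symmetric group, which were found by Thoma \cite{Thoma}. Olshanski \cite{Olshanski} proved that $G_2$ is of type I, and the classification of its representations was completed by Okounkov \cite{Okounkov}. Neretin \cite{NeretinTri,NeretinSurvey} initiated the study of $G_n$ for $n\geq3$ and constructed many representations. To our knowledge, neither the list of spherical functions nor the type of $G_n$ was known for any $n\geq 3$. We determine the whole unitary dual for every $n$.

Write $[n]=\{1,\dots,n\}$. A \defin{datum} consists of $\Z/2$-graded Hilbert spaces $V_B$, one for each non-empty $B\subseteq[n]$, and an even unit vector
\[\xi=(\xi_\Pi)\in\bigoplus_{\Pi}\ \bigotimes_{B\in\Pi}V_B,\]
where $\Pi$ ranges over the partitions of $[n]$. We denote the datum simply by $\xi$. Let $\rho_B$ be the sum, over the partitions $\Pi\ni B$, of the partial traces on $V_B$ of the operators $\langle\cdot,\xi_\Pi\rangle\xi_\Pi$. It is an even, positive, trace class operator. The datum is \defin{reduced} if every $\rho_B$ is injective. An isomorphism of data is a family of even unitaries $V_B\to V'_B$ carrying $\xi$ to $\xi'$.

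The automorphism group $\Gamma_\xi$ of a reduced datum is compact, since it preserves the eigenspaces of the $\rho_B$. Each $t$ in the torus $\mathbb T_0=\{t\in\mathrm U(1)^n\colon t_1\cdots t_n=1\}$ defines a central element of $\Gamma_\xi$, which acts on $V_B$ by $\prod_{i\in B}t_i$.

\begin{theorem}[see Theorem \ref{thm.classification}]\label{thmintro.main}
The irreducible unitary representations of $G_n$ are parametrized, without repetition, by the triples $(\xi,\tau,\lambda)$, where $\xi$ is a reduced datum up to isomorphism, $\tau\in\widehat{\Gamma_\xi}$, and $\lambda=(\lambda_1,\dots,\lambda_n)$ is a tuple of Young diagrams such that
\begin{equation}\label{eq.admissible}
\tau(t)=t_1^{-|\lambda_1|}\cdots t_n^{-|\lambda_n|}\quad\text{for all }t\in\mathbb T_0.
\end{equation}
Every factor representation of $G_n$ is a multiple of an irreducible one.
\end{theorem}

The representations are explicit: they are the multiplicity spaces of a Schur--Weyl duality between $G_n$ and the compact groups $\Gamma_\xi\times\mathrm U(N)^n$.

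\begin{corollary}\label{corintro.typeI}
For every $n\geq1$, the group $G_n$ is of type I.
\end{corollary}

A \defin{spherical function} is the diagonal matrix coefficient of a $K$-invariant unit vector in an irreducible representation. To each datum we attach a function $\phi_\xi$ on $G_n$, obtained by contracting copies of $\xi$ against copies of its adjoint; see \eqref{eq.phi}. This gives Thoma's theorem in several variables.

\begin{corollary}\label{corintro.spherical}
The map $\xi\mapsto\phi_\xi$ is a bijection from the isomorphism classes of reduced data onto the spherical functions of $(G_n,K)$.
\end{corollary}

For $n=2$, a datum lies in $(V_1\otimes V_2)\oplus V_{12}$. The eigenvalues of $\rho_1$ on the even and odd parts of $V_1$ are the Thoma parameters $\alpha_k$ and $\beta_k$, and the component in $V_{12}$ has squared norm $1-\sum\alpha_k-\sum\beta_k$. For $n=3$, a datum lies in
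\[(V_1\otimes V_2\otimes V_3)\oplus(V_1\otimes V_{23})\oplus(V_2\otimes V_{13})\oplus(V_3\otimes V_{12})\oplus V_{123}.\]
Data in the first summand give the tensor product representations of \cite{NeretinTri}.\\

The proof goes as follows. Dissociation of $K$ turns a representation of $G_n$ into a representation of a category of diagrams. This step is the semigroup method of Olshanski and Neretin. For a factor representation, we complete the diagrams to a symmetric tensor category. If all of its objects had duals, the Doplicher--Roberts theorem \cite{DR} would identify it, but they do not. We therefore study the projection $z_X$ onto the part of an object $X$ spanned by its dualizable subobjects. On a tensor product $\bigotimes_{s\in S}X_s$, write $z_B$ for this projection applied to the factors in $B\subseteq S$.

\begin{theorem}[see Theorem \ref{thm.cluster}]\label{thmintro.cluster}
In every tensor W*-category, $z_Bz_C=z_{B\setminus C}\,z_{B\cap C}\,z_{C\setminus B}$ for all $B,C\subseteq S$.
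\end{theorem}

This identity forces the factors to gather in clusters, each of which is spanned by dualizable objects although none of its proper parts has any. The clusters produce the spaces $V_B$.

Some ingredients have earlier sources. The separation of finite from infinite statistics goes back to Doplicher, Haag and Roberts \cite{DHR}. The morphisms that we call nuclear are the thick morphisms of Stolz and Teichner \cite{ST}. Szegedy \cite{Szegedy} recovered finite dimensional tensors from their diagram invariants, assuming positivity across every edge cut. That assumption is not available here.

\paragraph{Consequences for Urysohn spaces.}
Let $\FSym(\Omega)$ be the countable group of finitely supported permutations. A subgroup of $\Sym(\Omega)$ acts on $\FSym(\Omega)^m$ by simultaneous conjugation. It is shown in \cite{BJJ} that de Finetti's theorem remains true when exchangeability is weakened to invariance under $\Isom(\U_\Delta)$. We prove the same for Thoma's theorem, in any number of variables.

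\begin{theorem}\label{thmintro.Urysohn}
Let $H\leq\Sym(\Omega)$ be a transitive dissociated group, for instance $\Isom(\Q\U)$ acting on $\Omega=\Q\U$, and let $m\geq1$. Every $H$-invariant positive definite function on $\FSym(\Omega)^m$ is $\Sym(\Omega)$-invariant. The extreme normalized ones are the functions
\[(h_1,\dots,h_m)\mapsto\phi_\xi(h_1,\dots,h_m,1),\]
where $\xi$ is a reduced datum for $n=m+1$.
\end{theorem}

This describes the spherical representations of $\FSym(\Omega)^m\rtimes H$. For $H\neq\Sym(\Omega)$, we do not classify the other ones.

\begin{corollary}\label{corintro.IRS}
Let $H$ be as above. Every $H$-invariant Borel probability measure on the space of subgroups of $\FSym(\Omega)$ is invariant under conjugation by $\Sym(\Omega)$.
\end{corollary}

Such a measure is therefore one of the invariant random subgroups of $\FSym(\Omega)$ studied by Vershik \cite{Vershik}.

\section{Background on representations and tensor categories}

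Hilbert spaces are complex and unitary representations are continuous. Let $H\leq\Sym(\Omega)$ be closed and let $H_A$ be the pointwise stabilizer of a finite set $A$. Given a unitary representation of $H$ on $\HH$, we write $\HH_A$ for the space of $H_A$-invariant vectors and $p_A$ for the projection onto it. Following \cite{BJJ,BJJ2}, the group $H$ is \defin{dissociated} if $p_Ap_B=p_{A\cap B}$ for all finite $A,B$ in every unitary representation. The groups $\Isom(\U_\Delta)$ are dissociated \cite[Sec.~4]{BJJ}. The case $\Delta=\{0,1\}$ is that of $\Sym(\Omega)$, where this also follows from \cite{Lieberman}.

Graded Hilbert spaces form a symmetric monoidal category, whose morphisms are the even operators and whose symmetry is $v\otimes w\mapsto(-1)^{|v||w|}w\otimes v$. In any symmetric monoidal category, we use the symmetry to form tensor products indexed by unordered finite sets, and we omit the structure isomorphisms.

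A \defin{tensor C*-category} will mean an essentially small \emph{symmetric} monoidal C*-category with unitary structure isomorphisms, finite direct sums, subobjects, and $\End(\one)=\C$. An object $Y$ is \defin{simple} if $\End(Y)=\C$. An object $U$ is \defin{dualizable} if there are $\alpha\colon U\otimes\bar U\to\one$ and $\beta\colon\one\to\bar U\otimes U$ with
\[(\alpha\otimes1_U)(1_U\otimes\beta)=1_U,\qquad(1_{\bar U}\otimes\alpha)(\beta\otimes1_{\bar U})=1_{\bar U}.\]
The dualizable objects form a tensor C*-category in which every object is a finite sum of simple ones. A \defin{fiber functor} is a symmetric monoidal $*$-functor, with unitary structure isomorphisms, to finite dimensional graded Hilbert spaces.

\begin{theorem}[Doplicher--Roberts, \cite{DR}; see also \cite{Muger}]\label{thm.DR}
Let $\DD$ be a tensor C*-category whose objects are all dualizable. Then $\DD$ has a fiber functor $\Phi$, unique up to unitary monoidal isomorphism. The group $\Gamma$ of unitary monoidal automorphisms of $\Phi$ is compact, and $\Phi$ induces an equivalence from $\DD$ to the category of finite dimensional unitary representations of $\Gamma$.
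\end{theorem}

This graded form reduces to the ungraded one by modifying the symmetry with the twist of $\DD$, which every fiber functor carries to the grading operator.

A \defin{tensor W*-category} is a tensor C*-category in which every $\End(X)$ is a von Neumann algebra and the maps $f\mapsto f\otimes1_Y$ are normal. If $Y$ is simple, then $\Hom(Y,X)$ is a Hilbert space for $\langle u,v\rangle=v^*u$. Suppose that $X$ is an orthogonal sum, possibly infinite, of simple subobjects. Then every normal $*$-functor $M$ to Hilbert spaces satisfies
\begin{equation}\label{eq.isotypic}
M(X)\simeq\bigoplus_Y M(Y)\otimes\Hom(Y,X),
\end{equation}
naturally in $X$. Here $Y$ ranges over the simple objects up to isomorphism, and the unitary is $\eta\otimes u\mapsto M(u)\eta$.

\section{Cluster decomposition}

Throughout this section, we work in a tensor W*-category.

\begin{definition}
For an object $X$, let $z_X\in\End(X)$ be the supremum of the projections onto dualizable subobjects of $X$. A morphism $f\colon X\to Y$ is \defin{nuclear} if
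\[f=(\alpha\otimes1_Y)(1_X\otimes\beta)\]
for some object $W$ and some $\alpha\colon X\otimes W\to\one$ and $\beta\colon\one\to W\otimes Y$.
\end{definition}

The identity of a dualizable object is nuclear. A composition of morphisms is nuclear as soon as one of them is.

\begin{lemma}\label{lem.z}
Let $f\colon X\to Y$ be a morphism.
\begin{enumerate}
\item\label{item.nuclear} If $f$ is nuclear, then $fz_X=f$.
\item\label{item.natural} We always have $z_Yf=fz_X$.
\end{enumerate}
Moreover, the following hold for all objects $X,Y$.
\begin{enumerate}\setcounter{enumi}{2}
\item\label{item.dual} If $U$ is dualizable, then $z_{U\otimes X}=1_U\otimes z_X$.
\item\label{item.product} $z_{X\otimes Y}(z_X\otimes1_Y)=z_X\otimes z_Y$. In particular, $z_X\otimes z_Y\leq z_{X\otimes Y}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\begin{enumerate}
\item Let $\varepsilon>0$. The spectral projection of $f^*f$ for $[\varepsilon,\infty)$ is a left multiple of $f$, hence nuclear. So the corresponding subobject $U$ has a nuclear identity, say $1_U=(\alpha\otimes1_U)(1_U\otimes\beta)$. It follows that $e=(1_W\otimes\alpha)(\beta\otimes1_W)$ satisfies $(e\otimes1_U)\beta=\beta$, $\alpha(1_U\otimes e)=\alpha$ and $e^2=e$. The range of $e$ is then a dual of $U$. Letting $\varepsilon\to0$, we see that the support of $f$ is below $z_X$.

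\item Let $u\colon U\to X$ be a dualizable subobject. Then $fuu^*f^*$ is nuclear, so $z_Yfu=fu$ by Item \ref{item.nuclear}. Hence $z_Yfz_X=fz_X$. The same identity for $f^*$ gives $z_Yfz_X=z_Yf$.

\item Tensor products of dualizable objects are dualizable, so $z_{U\otimes X}\geq1_U\otimes z_X$ by normality. Conversely, let $w\colon U'\to U\otimes X$ with $U'$ dualizable. By duality, $w$ corresponds to a morphism $w'\colon\bar U\otimes U'\to X$, and $z_Xw'=w'$ by Item \ref{item.natural}. Thus $(1_U\otimes z_X)w=w$.

\item For a dualizable subobject $u\colon U\to X$, Items \ref{item.natural} and \ref{item.dual} give $z_{X\otimes Y}(u\otimes1_Y)=u\otimes z_Y$. So $z_{X\otimes Y}-1_X\otimes z_Y$ vanishes on every $uu^*\otimes1_Y$, hence on their supremum $z_X\otimes1_Y$.\qedhere
\end{enumerate}
\end{proof}

Let $(X_s)_{s\in S}$ be a finite family of objects. For $B\subseteq S$, put $X_B=\bigotimes_{s\in B}X_s$. We write $z_B$ both for $z_{X_B}$ and for its amplification to $X_S$.

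\begin{theorem}\label{thm.cluster}
For all $B,C\subseteq S$, we have $z_Bz_C=z_{B\setminus C}\,z_{B\cap C}\,z_{C\setminus B}$. In particular, the $z_B$ commute. For $\emptyset\neq B\subseteq S$ and $D\subseteq S$, define
\[q_B=z_B\prod_{\emptyset\neq C\subsetneq B}(1-z_C),\qquad r_D=\prod_{\emptyset\neq C\subseteq D}(1-z_C).\]
Then we have the following sums of pairwise orthogonal projections, the first one being over the partitions of $S$:
\begin{equation}\label{eq.cluster}
z_S=\sum_{\Pi}\ \prod_{B\in\Pi}q_B,\qquad 1=\sum_{D\subseteq S}r_D\,z_{S\setminus D}.
\end{equation}
\end{theorem}

\begin{proof}
Put $X=X_{B\setminus C}$, $W=X_{B\cap C}$ and $Y=X_{C\setminus B}$. Let $u\colon U\to X\otimes W$ and $u'\colon U'\to W\otimes Y$ be dualizable subobjects, and consider
\[f=(u^*\otimes1_Y)(1_X\otimes u')\colon X\otimes U'\to U\otimes Y.\]
By duality for $U$ and $U'$, the morphisms $u^*$ and $u'$ correspond to $\alpha\colon\bar U\otimes X\otimes W\to\one$ and $\beta\colon\one\to W\otimes Y\otimes\bar U'$. Then $f$ corresponds to
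\[f'=(\alpha\otimes1)(1\otimes\beta)\colon\bar U\otimes X\to Y\otimes\bar U',\]
which is nuclear. Items \ref{item.nuclear} and \ref{item.dual} of Lemma \ref{lem.z} give $f'=f'(1\otimes z_X)$, that is, $f=f(z_X\otimes1)$. Taking suprema over $u$ and $u'$, we get $z_B(1-z_{B\setminus C})z_C=0$. Now Item \ref{item.product} and its adjoint yield
\[z_Bz_C=z_B\,z_{B\setminus C}\,z_C=z_{B\setminus C}\,z_{B\cap C}\,z_C=z_{B\setminus C}\,z_{B\cap C}\,z_{C\setminus B}\leq z_{B\cup C}.\]

Let $e$ be a minimal projection of the commutative algebra generated by the $z_B$. By the last display, the family $\{B\colon e\leq z_B\}$ is closed under differences, intersections and unions. It contains $\emptyset$. So it consists of the unions of blocks of a partition $\Pi_e$ of some subset $S\setminus D_e$. Then $e\leq q_B$ if and only if $B\in\Pi_e$, and $e\leq r_Dz_{S\setminus D}$ if and only if $D=D_e$. This proves \eqref{eq.cluster}.
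\end{proof}

We denote by $Z_B$, $Q_B$ and $R_B$ the subobjects of $X_B$ defined by $z_B$, $q_B$ and $r_B$.

Call an object $X$ \defin{discrete} if $z_X=1$. By Lemma \ref{lem.z}, the objects $Z_B$ and $Q_B$ are discrete, and discreteness passes to subobjects and tensor products. By Zorn's lemma, a discrete object is an orthogonal sum of simple dualizable objects. Formula \eqref{eq.isotypic} therefore extends a fiber functor on the dualizable objects to a normal functor on the discrete ones. The extension is again symmetric monoidal, because the tensor product distributes over orthogonal sums by normality. Unitary monoidal isomorphisms extend in the same way.

\section{The multisymmetric groups}

\subsection{Representations and diagrams}

A \defin{colored set} is a finite set $S$ with a map to $[n]$, whose fibers are denoted by $S_i$. Bijections of colored sets always preserve colors. We view $[n]$ and its subsets as colored sets, and we put $\ul P=P\times[n]$ for a finite set $P$. A colored set is \defin{balanced} if it is isomorphic to some $\ul P$.

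A \defin{diagram} from $S$ to $T$ is given by two finite sets $P,P'$ and a bijection $w\colon S\sqcup\ul P\to T\sqcup\ul{P'}$. It is unchanged if we rename the elements of $P$ or $P'$, or if we adjoin $p$ to $P$ and $p'$ to $P'$ with $w(p,i)=(p',i)$ for all $i$. The adjoint is given by $w^{-1}$ and the tensor product by disjoint union. The composition of $(P_1,P_1',w_1)$ followed by $(P_2,P_2',w_2)$ is
\[\big(P_1\sqcup P_2,\ P_1'\sqcup P_2',\ (w_2\sqcup\mathrm{id}_{\ul{P_1'}})(w_1\sqcup\mathrm{id}_{\ul{P_2}})\big).\]
We obtain a symmetric monoidal $*$-category. Let $c\colon\emptyset\to[n]$ be the diagram with $|P|=1$ and $P'=\emptyset$. Then $c^*c=1$, and the diagram $(P,P',w)$ equals
\begin{equation}\label{eq.normal.form}
(1_T\otimes c^{\otimes P'})^*\,w\,(1_S\otimes c^{\otimes P}).
\end{equation}

A \defin{module} is a $*$-functor from diagrams to Hilbert spaces. By \eqref{eq.normal.form}, diagrams act as contractions. Intertwiners of modules are uniformly bounded natural transformations. A module is \defin{balanced} if it vanishes on the unbalanced sets. No diagram joins a balanced set to an unbalanced one, so every module has a balanced part, which is a direct summand.

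The next correspondence is due to Olshanski and Neretin \cite{Olshanski,NeretinSurvey}. We derive it from dissociation. The spaces $\HH_A$ refer to the subgroup $K$.

\begin{proposition}\label{prop.modules}
Setting $M(\ul A)=\HH_A$ for finite $A\subseteq\Omega$ gives an equivalence between unitary representations of $G_n$ and balanced modules.
\end{proposition}

\begin{proof}
Say that a finite set $F$ \emph{carries} $g\in G_n$ if the $g_i$ agree outside $F$. Then $gF=g_iF$ does not depend on $i$, the element $g$ induces a bijection $\ul F\to\ul{gF}$, and $gK_Fg^{-1}=K_{gF}$. If $A\subseteq F$ and $B\subseteq gF$, this bijection is a diagram $[g]_{B,A}\colon\ul A\to\ul B$, which does not depend on $F$.

Every diagram $\ul A\to\ul B$ has this form: place $P$ in $\Omega\setminus A$ and $P'$ in $\Omega\setminus B$, and extend $w$ diagonally. If $[g]_{B,A}=[g']_{B,A}$, then some element of $K_Bg'K_A$ agrees with $g$ on a set $F\supseteq A$ carrying both, and so lies in $gK_F$. Thus the diagrams $\ul A\to\ul B$ are the double cosets $K_B\backslash G_n/K_A$.

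Given a representation $\pi$, let $[g]_{B,A}$ act by $p_B\pi(g)|_{\HH_A}$. This respects adjoints. Consider $[h]_{B,A}$ and $[g]_{C,B}$, defined by means of sets $F_h$ and $F_g$. After multiplying $g$ on the right by an element of $K_B$, we may assume that $F_g\cap hF_h=B$. Then $[gh]_{C,A}=[g]_{C,B}[h]_{B,A}$, and dissociation gives
\[p_C\pi(gh)p_A=p_C\pi(g)\,p_{F_g}\,p_{hF_h}\,\pi(h)p_A=p_C\pi(g)\,p_B\,\pi(h)p_A.\]
So we have a balanced module.

Conversely, let $M$ be a balanced module. Let $\HH$ be the inductive limit of the spaces $M(\ul A)$ along the isometries $[1]_{B,A}$ for $A\subseteq B$. The bijections $\ul F\to\ul{gF}$ define a unitary representation $\pi$ on $\HH$. It is continuous because $K_A$ fixes $M(\ul A)$. By \eqref{eq.normal.form}, the compression of $\pi(g)$ from $M(\ul A)$ to $M(\ul B)$ is $M([g]_{B,A})$.

It remains to check that $\HH_A=M(\ul A)$. Let $A\subseteq B$ and $\eta\in M(\ul B)\ominus M(\ul A)$. Choose $k_1,k_2,\ldots\in K_A$ such that the sets $k_lB$ pairwise meet in $A$. Since every diagram $[1]_{C,C'}$ factors through $\ul{C\cap C'}$, the vectors $\pi(k_l)\eta$ are pairwise orthogonal. Hence $p_A\eta=0$, as required. Finally, intertwiners correspond under restriction to the spaces $\HH_A$, whose union is dense.
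\end{proof}

A diagram $d\colon\emptyset\to\emptyset$ is \defin{closed}. Closed diagrams are the elements of $K\backslash G_n/K$. Given a function $\phi$ on them, a \defin{$\phi$-module} is a module with $M(d\otimes1_S)=\phi(d)$ for all $d$ and $S$. In any module, the operators $M(d\otimes1_S)$ form an intertwiner which commutes with all intertwiners. Therefore \emph{every factor representation of $G_n$ is a $\phi$-module for some $\phi$}.

\subsection{The representations attached to a datum}

Fix a datum $\xi$. For a colored set $S$, define
\[E(S)=\bigoplus_\Pi\ \bigotimes_{B\in\Pi}V_B.\]
Here $\Pi$ ranges over the partitions of $S$ into blocks without repeated color, and a block is identified with its set of colors. Thus $E(\emptyset)=\C$ and $\xi\in E([n])$. Bijections act by unitaries, with the sign rule. There are canonical isometries
\[j\colon E(S)\otimes E(T)\to E(S\sqcup T),\]
whose range is the sum of the terms in which $S$ is a union of blocks.

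Let $1_S\otimes c$ act by the isometry $\eta\mapsto j(\eta\otimes\xi)$. Its adjoint kills the terms in which the new copy of $[n]$ is not a union of blocks, and pairs that copy with $\xi$ in the other terms. These operators are compatible with bijections of $S$. Two of them acting on disjoint copies of $[n]$ commute, with no sign since $\xi$ is even. Hence \eqref{eq.normal.form} makes $E$ a module, and
\begin{equation}\label{eq.j}
E(f\otimes f')\,j=j\,(E(f)\otimes E(f'))
\end{equation}
for all diagrams $f,f'$. In particular, $E$ is a $\phi_\xi$-module, where
\begin{equation}\label{eq.phi}
\phi_\xi(g)=\big\langle g\cdot\xi^{\otimes F},\ \xi^{\otimes gF}\big\rangle_{E(\ul{gF})}
\end{equation}
for any $F$ carrying $g$. Replacing each $V_B$ by the support of $\rho_B$ gives a reduced datum with the same function $\phi_\xi$.

Now let $\xi$ be reduced and $N\geq0$. Enlarge each $V_{\{i\}}$ to $V_{\{i\}}\oplus\C^N$, with $\C^N$ even, and keep the same vector $\xi$. The construction above gives a $\phi_\xi$-module $E^N$ containing $E$, on which $\Gamma_\xi\times\mathrm U(N)^n$ acts by intertwiners. Its balanced part is a representation of $G_n$ on
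\[\HH_\xi^N=\varinjlim_{A}E^N(\ul A),\]
which commutes with $\Gamma_\xi\times\mathrm U(N)^n$.

\subsection{Recovering the datum}

Fix a function $\phi$ for which a non-zero $\phi$-module exists.

\begin{lemma}\label{lem.W}
There are a tensor W*-category $\WW_\phi$ and a symmetric monoidal $*$-functor $S\mapsto X_S$ from diagrams to $\WW_\phi$ with the following properties.
\begin{enumerate}
\item Every object is a subobject of a finite sum of objects $X_S$.
\item Diagrams span a $\sigma$-weakly dense subspace of $\Hom(X_S,X_T)$, and each closed diagram $d$ becomes the scalar $\phi(d)$.
\item Every $\phi$-module extends to a normal $*$-functor on $\WW_\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M_u$ be the direct sum of all the $\phi$-modules generated by one vector, taken up to isomorphism. Define $\Hom(X_S,X_T)$ as the $\sigma$-weakly closed span of the operators $M_u(f)$, for diagrams $f\colon S\to T$. Every $\phi$-module is a summand of a multiple of $M_u$, so it extends normally to these spaces.

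For fixed $T$, the functor $S\mapsto M_u(S\sqcup T)$ is a $\phi$-module. Its extension defines a normal $*$-functor $f\mapsto f\otimes1_T$. Define $1_T\otimes f$ in the same way, and put $f\otimes f'=(f\otimes1)(1\otimes f')$. The interchange law and the naturality of the structure isomorphisms hold for diagrams. They extend by normality, one variable at a time. Shifting a non-zero $\phi$-module by a suitable $T$ also shows that $M_u(\emptyset)\neq0$, so $\End(\one)=\C$. Finally, adjoin finite direct sums and subobjects.
\end{proof}

By density, intertwiners of $\phi$-modules are natural on $\WW_\phi$. Similarly, if $\phi=\phi_\xi$, then \eqref{eq.j} holds in $E$ and $E^N$ for all morphisms of $\WW_\phi$. Let $\DD_\phi$ be the category of dualizable objects of $\WW_\phi$. Each of its simple objects embeds in some $X_S$, hence in $Z_S$. Here we apply the notation of Theorem \ref{thm.cluster} to $X_S=\bigotimes_{s\in S}X_{\{s\}}$.

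\begin{proposition}\label{prop.existence}
There is a reduced datum $\xi$ with $\phi=\phi_\xi$.
\end{proposition}

\begin{proof}
Let $\Phi$ be a fiber functor on $\DD_\phi$, extended to the discrete objects. Put $V_B=\Phi(Q_B)$ for $\emptyset\neq B\subseteq[n]$. By Theorem \ref{thm.cluster},
\[\Phi(Z_S)=\bigoplus_\Pi\ \bigotimes_{B\in\Pi}\Phi(Q_B),\]
the sum being over all the partitions of $S$. So $E(S)$ embeds isometrically in $\Phi(Z_S)$, compatibly with bijections and with tensor products, and $E([n])=\Phi(Z_{[n]})$.

The isometry $c\colon\one\to X_{[n]}$ takes its values in $Z_{[n]}$. Hence $\xi=\Phi(c)1$ is an even unit vector of $E([n])$. For a closed diagram $d=(P,P',w)$, we get
\[\phi_\xi(d)=\big\langle w\cdot\xi^{\otimes P},\xi^{\otimes P'}\big\rangle=\Phi\big((c^{\otimes P'})^*\,w\,c^{\otimes P}\big)=\phi(d).\]
It remains to pass to the associated reduced datum.
\end{proof}

From now on, $\xi$ is \emph{any} reduced datum with $\phi_\xi=\phi$. We show that the clusters of Theorem \ref{thm.cluster} are the blocks of the model. For $T\subseteq S$, let $y_T$ be the projection of $E^N(S)$ onto $j(E(T)\otimes E^N(S\setminus T))$.

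\begin{lemma}\label{lem.blocks}
For all $T\subseteq S$ and $N\geq0$, we have $E^N(z_T)=y_T$ on $E^N(S)$.
\end{lemma}

\begin{proof}
We first show that $E^N(z_T)\leq y_T$. Let $e$ be the projection onto a simple dualizable subobject of $X_T$. Its dual embeds in some $X_{T'}$. So $e=(\alpha\otimes1)(1\otimes\beta)$ with $\alpha\colon X_{T\sqcup T'}\to\one$ and $\beta\colon\one\to X_{T'\sqcup T''}$, where $T''$ is a copy of $T$. Put $a=E(\alpha^*)1\in E(T\sqcup T')$ and $b=E(\beta)1\in E(T'\sqcup T'')$. For $\eta,\eta'\in E^N(S)$, formula \eqref{eq.j} gives
\[\big\langle E^N(e\otimes1_{S\setminus T})\eta,\eta'\big\rangle=\big\langle j(\eta\otimes b),\ j(a\otimes\eta')\big\rangle\]
in $E^N(S\sqcup T'\sqcup T'')$, where $\eta'$ is placed on $(S\setminus T)\sqcup T''$. A partition contributes to the right-hand side only if both $S$ and $T\sqcup T'$ are unions of blocks. Then so is their intersection $T$. Moreover, $a$ has no component in the added spaces $\C^N$. So the right-hand side vanishes whenever $y_T\eta=0$. The inequality follows by taking the supremum over $e$.

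For the converse, by \eqref{eq.j} it suffices to show that $E(z_T)$ is the identity on $E(T)$. We use induction on $|T|$, the case $T=\emptyset$ being clear. By Item \ref{item.product} of Lemma \ref{lem.z} and the induction hypothesis, $E(z_T)$ is the identity on every term with at least two blocks. This leaves the term $V_T$, when $T$ has no repeated color. By induction again, $s=\prod_{\emptyset\neq C\subsetneq T}(1-z_C)$ acts on $E(T)$ as the projection onto $V_T$.

Let $w$ be the permutation of $T\sqcup[n]$ which exchanges $T$ with its copy inside $[n]$, and consider
\[f=(1_T\otimes c^*)\,w\,(1_T\otimes c).\]
For $|T|=1$, this is the operator used in \cite{Olshanski,Okounkov}. It is nuclear, with $W=X_{[n]\setminus T}$, $\alpha=c^*$ and $\beta=c$. Write the component of $\xi$ in $V_T\otimes E([n]\setminus T)$ as $\sum_k\sigma_kv_k\otimes v'_k$, with $\sigma_k>0$ and with homogeneous orthonormal families $(v_k)$ and $(v'_k)$. As $\xi$ is reduced, $(v_k)$ is a basis of $V_T$. The definition of $E$ gives
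\[E(sfs)v_k=(-1)^{|v_k|}\sigma_k^2\,v_k.\]
Since $sfs$ is nuclear, we have $z_T\,sfs=sfs$ by Lemma \ref{lem.z}. So $E(z_T)$ fixes every $v_k$.
\end{proof}

\begin{proposition}\label{prop.uniqueness}
A reduced datum is determined by $\phi_\xi$ up to isomorphism. The functor $E$ is an equivalence from $\DD_\phi$ to the category of finite dimensional unitary representations of $\Gamma_\xi$.
\end{proposition}

\begin{proof}
Lemma \ref{lem.blocks} with $N=0$ gives $E(Z_S)=E(S)$ and $E(Q_B)=V_B$ for $B\subseteq[n]$. It also shows that $j$ maps $E(Z_S)\otimes E(Z_T)$ onto $E(Z_S\otimes Z_T)$. With \eqref{eq.j}, this makes $E$ a symmetric monoidal $*$-functor from discrete objects to graded Hilbert spaces. A dualizable Hilbert space is finite dimensional, so $E$ is a fiber functor on $\DD_\phi$.

Let $\xi'$ be another reduced datum with $\phi_{\xi'}=\phi$, and let $E'$ be its module. An isomorphism $\xi\to\xi'$ induces a unitary monoidal isomorphism $E\to E'$. Conversely, let $\theta$ be a unitary monoidal isomorphism between the two fiber functors, extended to discrete objects. It gives even unitaries $\theta_{Q_B}\colon V_B\to V'_B$. Being monoidal and natural, $\theta$ acts on each $E(S)$ by the tensor products of these unitaries. Naturality with respect to $c$ shows that it carries $\xi$ to $\xi'$.

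Thus isomorphisms of data and of fiber functors are the same thing. For $\xi'=\xi$, we obtain a continuous isomorphism from the compact group $\Gamma_\xi$ onto the automorphism group of $E|_{\DD_\phi}$. Both assertions now follow from Theorem \ref{thm.DR}.
\end{proof}

\subsection{The classification}

For $\tau\in\widehat{\Gamma_\xi}$, let $U_\tau$ be the simple object of $\DD_\phi$ with $E(U_\tau)\simeq\tau$. Given a tuple $\lambda$ of $n$ Young diagrams, choose a colored set $D$ with $|D_i|=|\lambda_i|$. The group $\prod_i\Sym(D_i)$ acts on $R_D$. Let $R_\lambda$ be the range of a minimal projection of type $\lambda$ in its group algebra, and put
\[Y_{\tau,\lambda}=R_\lambda\otimes U_\tau.\]
We write $\mathbb S_\lambda^N=\bigotimes_i\mathbb S_{\lambda_i}(\C^N)$ for the corresponding product of Schur modules. It is an irreducible representation of $\mathrm U(N)^n$ if every $\lambda_i$ has at most $N$ rows, and is zero otherwise.

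\begin{lemma}\label{lem.simple}
The objects $Y_{\tau,\lambda}$ are simple and pairwise non-isomorphic, and every $X_S$ is an orthogonal sum of copies of them. Moreover, $E^N(Y_{\tau,\lambda})\simeq\tau\otimes\mathbb S_\lambda^N$ as a representation of $\Gamma_\xi\times\mathrm U(N)^n$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm.cluster}, $X_S$ is the orthogonal sum of the ranges of the isometries $\iota_D\colon R_D\otimes Z_{S\setminus D}\to X_S$. Each $Z_{S\setminus D}$ is a sum of objects $U_\tau$, and each $R_D$ is a sum of objects $R_\lambda$. This gives the decomposition of $X_S$.

Consider the linear combinations of the morphisms
\[\iota_{D'}(w\otimes f)\iota_D^*\colon X_S\to X_{S'},\]
where $w\colon D\to D'$ is a bijection and $f\colon Z_{S\setminus D}\to Z_{S'\setminus D'}$ is any morphism. They are closed under composition and adjoints. They include the bijections $S\to S'$ and the morphisms $1_S\otimes c$. By \eqref{eq.normal.form} they include all diagrams, so they are $\sigma$-weakly dense.

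Let $U\subseteq Z_T$ and $U'\subseteq Z_{T'}$ be simple and dualizable. Take $S=D\sqcup T$ and $S'=D'\sqcup T'$ above, and compress. We find that the morphisms $w\otimes f$ with $f\in\Hom(U,U')$ span a dense subspace of $\Hom(R_D\otimes U,R_{D'}\otimes U')$. This subspace is finite dimensional, so it is the whole space. Consequently, every endomorphism of $Y_{\tau,\lambda}$ is scalar, and there is no non-zero morphism between objects with different labels.

By Lemma \ref{lem.blocks}, the projection $E^N(r_Dz_T)$ selects the terms of $E^N(D\sqcup T)$ in which $T$ is a union of blocks labeled by the spaces $V_B$, while $D$ contains no such block. In these terms, $D$ consists of singletons labeled by $\C^N$. Thus
\[E^N(R_D\otimes Z_T)=j\big((\C^N)^{\otimes D}\otimes E(T)\big).\]
The formula for $E^N(Y_{\tau,\lambda})$ follows from \eqref{eq.j} and classical Schur--Weyl duality. For large $N$, it shows that $Y_{\tau,\lambda}\neq0$, so this object is simple.
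\end{proof}

\begin{theorem}\label{thm.classification}
Let $n\geq1$.
\begin{enumerate}
\item For every reduced datum $\xi$ and every pair $(\tau,\lambda)$ satisfying \eqref{eq.admissible}, there is an irreducible representation $\pi_{\xi,\tau,\lambda}$ of $G_n$, such that for all $N\geq0$,
\[\HH_\xi^N\simeq\bigoplus_{(\tau,\lambda)}\pi_{\xi,\tau,\lambda}\otimes\tau\otimes\mathbb S_\lambda^N\]
as a representation of $G_n\times\Gamma_\xi\times\mathrm U(N)^n$.
\item We have $\pi_{\xi,\tau,\lambda}\simeq\pi_{\xi',\tau',\lambda'}$ if and only if $\lambda=\lambda'$ and an isomorphism $\xi\to\xi'$ carries $\tau$ to $\tau'$.
\item Every factor representation of $G_n$ is a multiple of some $\pi_{\xi,\tau,\lambda}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\phi=\phi_\xi$ and define $M_{\tau,\lambda}(S)=\Hom(Y_{\tau,\lambda},X_S)$. These are $\phi$-modules. Intertwiners between them are natural on $\WW_\phi$, so by the Yoneda lemma and Lemma \ref{lem.simple} they are irreducible and pairwise non-isomorphic. By \eqref{eq.isotypic}, every $\phi$-module $M$ decomposes as
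\begin{equation}\label{eq.decomposition}
M\simeq\bigoplus_{\tau,\lambda}M(Y_{\tau,\lambda})\otimes M_{\tau,\lambda}.
\end{equation}

Let us determine when $M_{\tau,\lambda}$ is balanced. Embed $U_\tau$ in some $Z_T$, so that $M_{\tau,\lambda}(D\sqcup T)\neq0$, where $|D_i|=|\lambda_i|$. By irreducibility, $M_{\tau,\lambda}$ is balanced if and only if $|\lambda_i|+|T_i|$ does not depend on $i$, and otherwise its balanced part is zero. An element $t\in\mathbb T_0$ acts on $E(T)$, hence on $\tau$, by $\prod_it_i^{|T_i|}$. So this condition is exactly \eqref{eq.admissible}. When it holds, let $\pi_{\xi,\tau,\lambda}$ be the representation given by Proposition \ref{prop.modules}.
\begin{enumerate}
\item Apply \eqref{eq.decomposition} to $E^N$, use Lemma \ref{lem.simple}, and take balanced parts.
\item The representation determines $\phi_\xi$, hence $\xi$ by Proposition \ref{prop.uniqueness}. For fixed $\xi$, the modules $M_{\tau,\lambda}$ are pairwise non-isomorphic.
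\item A factor representation is a balanced $\phi$-module for some $\phi$, and $\phi=\phi_\xi$ by Proposition \ref{prop.existence}. Since it is a factor representation, only one term of \eqref{eq.decomposition} is non-zero.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Corollary \ref{corintro.typeI}]
It suffices to treat a representation $\pi$ on a separable space. Disintegrate its module over the center of $\pi(G_n)''$. There are countably many diagrams between the sets $\ul A$, so almost every fiber is a balanced module on which the closed diagrams act as scalars. By Proposition \ref{prop.existence} and \eqref{eq.decomposition}, the corresponding representation is a direct sum of irreducible ones. So $\pi(G_n)''$ is a direct integral of type I algebras, and is of type I.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corintro.spherical}]
The space of $K$-invariant vectors of $\pi_{\xi,\tau,\lambda}$ is $\Hom(Y_{\tau,\lambda},\one)$. It is non-zero exactly when $\tau$ is trivial and all the $\lambda_i$ are empty. In that case it is a line, on which the closed diagrams act by $\phi_\xi$. Injectivity is Proposition \ref{prop.uniqueness}.
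\end{proof}

\section{A Thoma theorem for $\Isom(\U_\Delta)$}

Let $H\leq\Sym(\Omega)$ be transitive and dissociated. By \cite[Rem.~3.2]{BJJ}, we have $\langle H_A,H_B\rangle=H_{A\cap B}$ for all finite $A,B$, and $H_A$ has no finite orbit in $\Omega\setminus A$.

\begin{proof}[Proof of Theorem \ref{thmintro.Urysohn}]
Let $\psi$ be an $H$-invariant positive definite function on $L=\FSym(\Omega)^m$. Write $\psi(g)=\langle\pi(g)\omega,\omega\rangle$ with $\omega$ cyclic. The formula $k\cdot\pi(g)\omega=\pi(kgk^{-1})\omega$ defines a unitary representation of $H$. It is continuous, since $\pi(g)\omega\in\HH_F$ whenever $g$ is supported in $F$.

Fix a non-empty $B\subseteq[m]$. Let $(x\,y)\in L$ denote the element which is the transposition of $x$ and $y$ in the coordinates of $B$, and the identity in the others. Fix also a finite set $F$, a point $a\in F$ and an element $g\in L$ supported in $F$. For $x\notin F$, put
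\[\eta_x=p_F\,\pi\big((a\,x)g\big)\omega.\]

\begin{claim*}
The vector $\eta_x$ does not depend on $x$.
\end{claim*}

\begin{cproof}
Fix $x\notin F$ and define $f(y)=\langle\eta_x,\eta_y\rangle$ for $y\notin F$. This function is $H_F$-invariant. Let $y\notin F\cup\{x\}$. We use dissociation for $F\cup\{x\}$ and $F\cup\{y\}$, the identity $(a\,y)(a\,x)=(a\,x)(x\,y)$, and the fact that $(x\,y)$ commutes with $g$. They give
\[f(y)=\psi\big(g^{-1}(a\,y)(a\,x)g\big)=\big\langle\pi((x\,y))\omega,\ \pi(g^{-1}(a\,x)g)\omega\big\rangle.\]
The last two vectors lie in $\HH_{\{x,y\}}$ and $\HH_{F\cup\{x\}}$. By dissociation, we may replace the first one by $p_{\{x\}}\pi((x\,y))\omega$, which depends only on the orbit of $y$ under the stabilizer $H_x$.

The elements $k\in H$ such that $f\circ k=f$ outside a finite set therefore form a subgroup containing $H_F$ and $H_x$. This subgroup is $H$. For $k\in H$, the set of points outside $F\cup k^{-1}F$ where $f\circ k\neq f$ is finite and $H_{F\cup k^{-1}F}$-invariant, hence empty. By transitivity, $f$ is constant on $\Omega\setminus F$. So $\langle\eta_x,\eta_y\rangle=\lVert\eta_x\rVert^2$ for all $x,y\notin F$, and $\eta_x=\eta_y$.
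\end{cproof}

Let $h\in L$ be supported in $F\cup\{x\}$, where $F$ is finite and non-empty and $x\notin F$. Let $y\notin F$, and let $h'$ be obtained from $h$ by renaming $x$ as $y$. We show that $\psi(h')=\psi(h)$. We may assume that $B=\{i\colon h_i(x)\neq x\}$ is non-empty. For $a\in F$, each $h_i$ with $i\in B$ lies in the double coset of the transposition of $a$ and $x$ modulo $\Sym(F)$. So $h=g'(a\,x)g$ and $h'=g'(a\,y)g$, with $g,g'$ supported in $F$. By the claim,
\[\psi(h)=\langle\eta_x,\pi(g')^{-1}\omega\rangle=\langle\eta_y,\pi(g')^{-1}\omega\rangle=\psi(h').\]
Every $\Sym(\Omega)$-conjugate of $h$ is reached by finitely many such renamings. Thus $\psi$ is $\Sym(\Omega)$-invariant.

Finally, $G_{m+1}=L\rtimes K$, where $h\in L$ is identified with $(h,1)$. The construction at the start of the proof, applied to $\Sym(\Omega)$, identifies the normalized invariant positive definite functions on $L$ with the positive definite functions on $G_{m+1}$ that equal $1$ on $K$. The latter form a face of the set of all normalized positive definite functions. Their extreme points are therefore the spherical functions, and Corollary \ref{corintro.spherical} applies.
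\end{proof}

\begin{proof}[Proof of Corollary \ref{corintro.IRS}]
Let $\nu$ be such a measure. For every $m$, the function
\[(h_1,\dots,h_m)\mapsto\nu\{\Lambda\colon h_1,\dots,h_m\in\Lambda\}\]
is $H$-invariant. It is positive definite, being the average of the indicator functions of the subgroups $\Lambda^m$. By Theorem \ref{thmintro.Urysohn}, it is $\Sym(\Omega)$-invariant. These functions determine $\nu$.
\end{proof}

\section{A discussion on limits of tensors}

Call a datum \defin{elementary} if $V_B=0$ whenever $|B|\geq2$ and the remaining spaces are finite dimensional. It is then a vector of $V_1\otimes\dots\otimes V_n$, and the values of $\phi_\xi$ are its usual contraction invariants. The spaces $V_B$ with $|B|\geq2$ record what happens to these invariants as the dimensions grow.

\begin{corollary}
Every spherical function of $(G_n,K)$ is a pointwise limit of functions attached to elementary data.
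\end{corollary}

\begin{proof}
By Corollary \ref{corintro.spherical}, the function is some $\phi_\xi$. Since $\phi_\xi(g)$ is norm continuous in $\xi$, we may assume that every $V_B$ is finite dimensional. For $i\in B$, let $V_{B,i}$ be $V_B$ if $i=\min B$, and $\C$ otherwise. For $d\geq1$, put $V'_i=\bigoplus_{B\ni i}V_{B,i}\otimes\C^d$. The even isometries
\[V_B\to\bigotimes_{i\in B}V'_i,\qquad v\mapsto v\otimes d^{-1/2}\sum_{k=1}^de_k^{\otimes B},\]
induce maps $J_S\colon E(S)\to\bigotimes_i(V'_i)^{\otimes S_i}$. They are compatible with bijections and tensor products, and isometric on each term of $E(S)$.

The images of the terms of two distinct partitions are orthogonal, unless each point of $S$ lies in blocks with the same set of colors in both. In that case the partitions have the same number $r$ of blocks, and their join has $r'<r$ blocks. The vectors in the factors $\C^d$ then have inner product $d^{r'-r}\leq1/d$. Hence $J_{[n]}$ is an isometry and $\lVert J_S^*J_S-1\rVert\to0$ as $d\to\infty$, for every $S$. By \eqref{eq.phi}, the functions of the elementary data $J_{[n]}\xi$ converge to $\phi_\xi$.
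\end{proof}

\end{document}
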